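\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{question}[equation]{Question}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ALF}{\mathrm{ALF}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}

\title{Finite-time singularities of Ricci flow near ALF instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every Riemannian Kerr metric has arbitrarily small perturbations whose Ricci flow becomes singular in finite time. The same holds for the Taub-Bolt metric and for the Chen-Teo metric with a reflection symmetry. This follows from a criterion without any smallness assumption: a toric metric with nonnegative scalar curvature, whose mass and rod length are both less than those of the instanton, develops a finite-time singularity. For the other Chen-Teo metrics, we show that a flow with less mass than the instanton either becomes singular or has degenerating rod lengths.
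\end{abstract}
\maketitle

\section*{Introduction}

Ricci-flat ALF $4$-manifolds are fixed points of the Ricci flow and are expected to model some of its infinite-time singularities. The classical non-hyperk\"ahler examples are the Kerr, Taub-Bolt and Chen-Teo metrics, where we count Schwarzschild as a Kerr metric. Biquard and Ozuch \cite{BO23} showed that all three are linearly unstable. Kim and Ozuch \cite{KO25} introduced a functional $\lambda_{\ALF}$ which is monotone along the flow, and deduced dynamical instability: the flow of a suitable small perturbation stays a definite distance away from the instanton. Ozuch \cite{Ozu26} then extended linear instability to all Ricci-flat ALF $4$-manifolds that have a bounded Killing field and are not locally hyperk\"ahler.

These results do not say where the flow goes. Simulations for Schwarzschild in a cavity \cite{HW06} and for Taub-Bolt \cite{HSW07} indicate that, on one side of the instanton, a $2$-sphere collapses in finite time. Ancient flows coming out of these two metrics are constructed in \cite{Tak14,Hug25}, and Hughes \cite{Hug24} found perturbations of Taub-Bolt, small in $L^2$, that form a singularity. These works concern cohomogeneity one backgrounds. The rotating Kerr metrics and the Chen-Teo metrics have only a torus of symmetries.

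\subsection*{Finite-time singularities}

Up to scale, the Chen-Teo metrics depend on a parameter $\beta\in(0,1)$. The one with $\beta=\frac12$ has an additional reflection symmetry, and we call it \emph{balanced}. We say that a Ricci flow is \emph{singular} if the maximal complete solution with bounded curvature on compact time intervals exists only for a finite time. Its curvature is then unbounded.

\begin{theorem}[Finite-time instability]\label{thm:A}
Let $g_*$ be any Kerr metric, the Taub-Bolt metric, or the balanced Chen-Teo metric. There is a family of metrics $g_s$ with nonnegative scalar curvature and
\[
|\nabla^k(g_s-g_*)|\le C_k|s|\,(1+r)^{-1-k}\qquad(k\ge0)
\]
such that the Ricci flow of $g_s$ is singular for every small $s<0$.
\end{theorem}

\subsection*{The instanton as a threshold}

Theorem \ref{thm:A} is a special case of a global statement. We call a metric \emph{admissible} if it has the toric symmetry and the asymptotics of $g_*$, and has nonnegative integrable scalar curvature; see Definition \ref{def:adm}. The conformal structure of its orbit space is encoded by a vector $\ell(g)$ of \emph{rod lengths}. This vector has one entry for Kerr and Taub-Bolt and two for Chen-Teo. We write $\ell_*=\ell(g_*)$ and $m_*$ for the mass of $g_*$. We normalize $\lambda_{\ALF}(g_*)=0$, so that $\lambda_{\ALF}(g)>0$ for every admissible $g$ of mass less than $m_*$.

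\begin{theorem}[Threshold]\label{thm:B}
Let $g_*$ be any Kerr, Taub-Bolt or Chen-Teo metric, and let $g$ be admissible with $\lambda_{\ALF}(g)>0$.
\begin{enumerate}
\item Either the Ricci flow of $g$ is singular, or its rod lengths degenerate:
\[
|\ell(g(t))|+\max_{j,k}\frac{\ell_j(g(t))}{\ell_k(g(t))}\longrightarrow\infty\qquad\text{as }t\to\infty.
\]
\item Suppose that $g_*$ is Kerr or Taub-Bolt, or that $g_*$ and $g$ are both balanced. Then $|\ell(g)|\neq|\ell_*|$. If $|\ell(g)|<|\ell_*|$, the flow is singular. If $|\ell(g)|>|\ell_*|$, it is singular or $|\ell(g(t))|\to\infty$.
\end{enumerate}
\end{theorem}

The proof follows the potential well method of Payne and Sattinger \cite{PS75}. The wall of the well is the toric mass comparison of Alaee, Khuri and Kunduri \cite{AKK26}, of which we prove the version that we need. Combined with a Cheeger deformation, it bounds $\lambda_{\ALF}$ inside the well. The main work is to show that a flow which stays there for all time subconverges to $g_*$, which monotonicity forbids. Since the end is collapsed, Perelman's noncollapsing estimate degenerates as $t\to\infty$. We use the bounded Killing field to obtain a three-dimensional entropy bound which is uniform in time, in the spirit of Lott's functionals on bundles \cite{Lot10}. We then apply Bamler's structure theory. The family $g_s$ is a nonlinear version of Ozuch's destabilizing tensor, and the inequality that makes it destabilizing is his \cite{Ozu26}.

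We do not identify the singularity model. We also do not prove singularity formation for the unbalanced Chen-Teo metrics, because we cannot exclude a flow with bounded $\lambda_{\ALF}$ and degenerating rod lengths.

\begin{question}
Does Theorem \ref{thm:A} hold for all Chen-Teo metrics, and for the metrics of \cite{LS25}?
\end{question}

\subsection*{Organization of the paper}
Section 1 sets up toric metrics and their rod lengths. Section 2 proves the mass inequalities and constructs $g_s$. Section 3 contains the uniform noncollapsing estimate, and Section 4 the curvature bounds at late times. Section 5 identifies the limit and proves the two theorems.

\section{Toric ALF metrics}

\begin{assumption}
Throughout, $(M,g_*)$ is a Kerr, Taub-Bolt or Chen-Teo metric, and $\sigma\in(\frac12,1)$ is fixed.
\end{assumption}

\subsection{The Ricci-flat metrics}
The manifold $M$ is simply connected and carries a $T^2$-action with $n=2$, $2$ or $3$ fixed points, respectively. The orbit space $\Sigma$ is a half-plane. The fixed points cut its boundary into \emph{rods} numbered $0,\dots,n$, of which the first and last are semi-infinite. Over the $j$-th rod a primitive lattice vector $v_j$ of the Lie algebra $\mathfrak t$ vanishes. There is a Killing field $\xi\in\mathfrak t$ such that
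\[
V:=|\xi|^2\to1\quad\text{at infinity}.
\]
With suitable signs, $\xi=\kappa(v_1-\beta v_0)$ with $\kappa>0$, and
\begin{equation}\label{eq:table}
\begin{array}{lll}
\text{Kerr:}& v_2=-v_0,&\beta\in[0,1),\\
\text{Taub-Bolt:}& v_2=v_1-v_0,&\beta=0,\\
\text{Chen-Teo:}& v_2=v_1-v_0,\quad v_3=-v_0,\quad&\beta\in(0,1).
\end{array}
\end{equation}
In each row, $\kappa$ fixes the scale and $\beta$ determines the metric up to equivariant homothety. For Kerr with the usual parameters, $\beta=|a|/\sqrt{m^2+a^2}$. For Chen-Teo, see \cite{BG23} or the closed formula in \cite[Theorem 10.1]{ADN26}. There the metric is encoded by a function $A+\sum a_k|z-z_k|$ with $\sum a_k=1$. Its slopes are $-\det(v_j,\xi)/\det(v_0,\xi)$, and smoothness makes its values at the $z_k$ proportional to $a_k^{-1/2}$. These conditions determine it up to scale and translation.

Reversing the order of the Chen-Teo rods replaces $\beta$ by $1-\beta$. Hence for $\beta=\frac12$ there is an isometry that normalizes $T^2$ and exchanges the two finite rods. Any toric metric with such an isometry is called \emph{balanced}.

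\begin{lemma}\label{lem:class}
Let $(X,h)$ be a complete simply connected toric Ricci-flat $4$-manifold with $\int|\Rm|^2<\infty$. Suppose that its rod vectors are $v_0,\dots,v_k$ for some $1\le k\le n$, and that $\xi$ is bounded on $X$. Then $k=n$ and $(X,h)$ is equivariantly homothetic to $(M,g_*)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{ADN26} the end of $X$ is ALE, ALF or AF, and the first is impossible as $\xi$ is bounded. The Li-Sun degrees of the two orientations then add up to $k\le3$ \cite[Remark 2.8]{ADN26}, so one of them is $0$ or $1$. By \cite[Theorem 7.4]{LS25}, $X$ is a Gibbons-Hawking space or is Hermitian and non-K\"ahler. By \cite{BG23,Li23} it is therefore multi-Taub-NUT, Kerr, Taub-Bolt or Chen-Teo. On multi-Taub-NUT spaces the bounded Killing field has $|\beta|=1$. So $X$ appears in \eqref{eq:table} with the same $\beta$ as $M$. No proper initial part of a row is a row with the same $\beta$.
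\end{proof}

Near infinity $g_*-g_\infty=O(r^{-1})$, where
\[
g_\infty=dr^2+r^2(d\theta^2+\sin^2\theta\,d\phi^2)+(dy+k_0\cos\theta\,d\phi)^2,\qquad \xi=\partial_y .
\]
For Kerr and Chen-Teo, $k_0=0$ and $(y,\phi)$ is identified by a screw motion, so the orbits of $\xi$ need not close. The notation $O(r^{-a})$ includes the bounds $O(r^{-a-k})$ on all $k$-th derivatives.

\subsection{Admissible metrics}
\begin{definition}\label{def:adm}
Let $\cC$ be the set of metrics $g$ on $M$ with $g-g_*=O(r^{-\sigma})$ that are invariant under $T^2$ and under the involution reversing both angles. We call $g\in\cC$ \emph{admissible} if $0\le R_g\in L^1$.
\end{definition}

Every $g\in\cC$ has the form $g_\Sigma+G_{ab}\,d\phi^ad\phi^b$. Put $\rho=\sqrt{\det G}$ and $|\nabla G|^2=\sum_i\Tr(G^{-1}\nabla_iG)^2$. For an invariant function $u>0$, put
\[
\Ric_u=\Ric-\nabla^2\log u,\qquad R_u=R-2\Delta\log u-|\nabla\log u|^2 .
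\]
The standard formulas for a torus bundle give, with $\varrho=u\rho$,
\begin{align}
R_u&=R_\Sigma-\tfrac14|\nabla G|^2-2\Delta_\Sigma\log\varrho-|\nabla\log\varrho|^2,\label{eq:Ru}\\
\Tr_\Sigma\Ric_u&=R_u+\varrho^{-1}\Delta_\Sigma\varrho.\label{eq:trace}
\end{align}

For $g\in\cC$, $h=g-g_\infty$ and $u=1+O(r^{-\sigma})$, define
\[
E(g,u)=\lim_{L\to\infty}\Big[\int_{r=L}(\operatorname{div}h-d\Tr h)(\partial_r)-\int_{r\le L}(R+|\nabla\log u|^2)\,u\,dv_g\Big],
\]
where the boundary integral is computed with $g_\infty$. As in \cite[Section 4]{KO25}, the limit exists because $2\sigma>1$, and
\begin{equation}\label{eq:first}
\delta E=\int_M\langle\Ric_u,\delta g\rangle\,u\,dv-\int_MR_u\,\delta(u\,dv).
\end{equation}
Like the mass, $E$ is unchanged by diffeomorphisms which differ from the identity by $O(r^{1-\sigma})$.

If $g$ is admissible, the boundary integral alone converges to the mass $m(g)$. Let
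\[
q(\varphi)=\int_M\big(4|\nabla\varphi|^2+R\varphi^2\big),\qquad \Lambda(g)=\inf_{\varphi-1\in C_c^\infty}q(\varphi)\ \ge0 .
\]
The functional of \cite{KO25}, with reference metric $g_*$, is $\lambda_{\ALF}=\Lambda-m+m_*$. In particular
\begin{equation}\label{eq:El}
E(g,u)=m(g)-q(\sqrt u)\le m_*-\lambda_{\ALF}(g).
\end{equation}

Balls of radius $L$ in $(M,g_*)$ have volume at least $c\min(L^4,L^3)$. By Li-Yau, the heat kernel of $g_*$ is at most $C(\tau^{-2}+\tau^{-3/2})$. The resulting Sobolev and logarithmic Sobolev inequalities pass to equivalent metrics. Thus, for $g\in\cC$, and with $R\ge0$ in the second inequality,
\begin{equation}\label{eq:init}
\|\psi\|_{L^2+L^6}\le C\|\nabla\psi\|_{L^2}\quad(\psi\in C_c^\infty),\qquad \mu(g,\tau)\ge-\tfrac12\log(1+\tau)-C .
\end{equation}
Here $\mu$ is Perelman's entropy.

The Ricci flow of an admissible metric exists for a short time, is unique, and preserves the symmetries and the condition $R\ge0$ \cite{Shi89,CZ06}. The maximum principle, applied to weighted norms of $\nabla^k\Rm$ as in \cite{Li18} and \cite[Section 3]{KO25}, gives $g(t)-g(0)=O(tr^{-2-\sigma})$ on compact time intervals. Hence $g(t)$ is admissible and its mass is constant. Since $\xi$ is Killing,
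\begin{equation}\label{eq:V}
\Ric(\xi,\xi)=|\nabla\xi|^2-\tfrac12\Delta V,\qquad(\partial_t-\Delta)V=-2|\nabla\xi|^2 .
\end{equation}
So $V\le V_0:=\sup V(\cdot,0)$, and $|\nabla V|^2\le4V_0|\nabla\xi|^2$.

We recall why $\Lambda$, and hence $\lambda_{\ALF}$, is nondecreasing. Take $0<\varphi\le1$ with $\varphi-1\in C_c^\infty$, and solve $-\partial_su=\Delta u-Ru$ on $[0,t]$ with $u(t)=\varphi^2$. Then $0<u\le1$ and $1-u=O(r^{-2-\sigma})$. No boundary terms arise in Perelman's computation \cite{Per02}, so
\begin{equation}\label{eq:mono}
\frac{d}{ds}q_{g(s)}(\sqrt u)=2\int_M|\Ric_u|^2u\,dv .
\end{equation}
Thus $\Lambda(g(s))\le q_{g(s)}(\sqrt u)\le q_{g(t)}(\varphi)$, and we take the infimum over $\varphi$.

\subsection{Rod lengths}
For $g\in\cC$, the surface $(\Sigma,g_\Sigma)$ has geodesic boundary and right-angled corners, and is asymptotic to a flat half-plane. Moreover $\Delta_\Sigma\rho=O(r^{-1-\sigma})$. The Dirichlet problem on a half-plane has no indicial root in $(0,1)$. Hence there is a unique harmonic function $\varrho_g$ on $\Sigma$ which vanishes on $\partial\Sigma$ and satisfies $\varrho_g-\rho=O(r^{1-\sigma})$. It depends continuously on $g$. By reflection across the rods and the maximum principle,
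\[
u_g:=\varrho_g/\rho=1+O(r^{-\sigma})
\]
is a smooth positive function on $M$.

With a harmonic conjugate $z$, the map $\zeta_g=z+i\varrho_g$ sends $\Sigma$ conformally onto the upper half-plane. These are Brill's coordinates. The entries of $\ell(g)\in(0,\infty)^{n-1}$ are the lengths of the images of the finite rods. They vary continuously along the Ricci flow, and they coincide if $g$ is balanced. By \eqref{eq:trace}, $u_{g_*}=1$.

If $\ell(g)=\ell(g')$, we may normalize $z$ so that $\zeta_g^{-1}\circ\zeta_{g'}$ preserves the corners. This map lifts to an equivariant diffeomorphism of $M$ which differs from the identity by $O(r^{1-\sigma})$. After pulling $g$ back, we may therefore assume $\zeta_g=\zeta_{g'}$.

\section{Mass inequalities and destabilizing perturbations}

\subsection{A lower bound in terms of the rod lengths}
The case $\ell(g)=\ell_*$ of the next proposition is a weighted form of the comparison theorem of \cite{AKK26}.

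\begin{proposition}\label{prop:wall}
There is a locally bounded function $e$ on $(0,\infty)^{n-1}$, continuous at $\ell_*$ with $e(\ell_*)=m_*$, such that $E(g,u_g)\ge e(\ell(g))$ for all $g\in\cC$.
\end{proposition}

\begin{proof}
We first construct a reference metric $g'$ with given rod lengths $\ell$. Take a compactly supported diffeomorphism $\Xi$ of $\mathbb C$ which commutes with conjugation, is a translation near the image of each corner under $\zeta_{g_*}$, and moves these points so that their gaps are $\ell$. Set
\[
g'=e^{2\alpha}\,|d(\Xi\circ\zeta_{g_*})|^2+G_{*ab}\,d\phi^ad\phi^b .
\]
We choose $\alpha$ even across the rods, so that $g'=g_*$ near the fixed points and near infinity, and so that $g'$ and $g_*$ agree on normal vectors along the rods. Then $g'$ is smooth and $\ell(g')=\ell$. The function $u'=u_{g'}$ equals $1$ near infinity, so $\Ric_{u'}$ has compact support. Locally in $\ell$ these choices can be made smoothly, with $g'=g_*$ at $\ell_*$.

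Now let $\ell(g)=\ell$ and arrange that $\zeta_g=\zeta_{g'}$. Write $\varrho$ for its imaginary part. For $0\le\theta\le1$ consider
\[
g_\theta=g'\exp\big(\theta\log(g'^{-1}g)\big),\qquad u_\theta=(u')^{1-\theta}u_g^\theta .
\]
These metrics are smooth, they induce the same conformal structure on $\Sigma$, and $u_\theta\rho_\theta=\varrho$. By \eqref{eq:Ru}, the density $(R+|\nabla\log u|^2)u\,dv$ is a constant multiple of
\[
\Big(R_\Sigma-\tfrac14|\nabla G|^2-2\Delta_\Sigma\log\rho-2\langle\nabla\log\varrho,\nabla\log\rho\rangle+|\nabla\log\varrho|^2\Big)\varrho\,dA .
\]
The conformal factor on $\Sigma$ has logarithm affine in $\theta$, and $\log\rho_\theta$ is affine in $\theta$. So all terms but the second are affine in $\theta$. The boundary term in $E$ is also affine, up to an error that tends to zero.

At each point, $G_\theta$ is a geodesic of length $d=|\log(G'^{-1}G)|$ in the nonpositively curved space of positive matrices. The Jacobi equation gives $\partial_\theta^2(|\nabla G_\theta|^2dA)\ge2|\nabla d|^2dA$. Therefore
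\[
E(g,u_g)\ge E(g',u')+\partial_\theta E|_{\theta=0}+\tfrac14\int_M|\nabla d|^2u'\,dv_{g'} .
\]
If $\delta g_\Sigma=2a\,g_\Sigma$, then $\delta(u\,dv)=2a\,u\,dv$. Since $\varrho$ is harmonic, \eqref{eq:trace} shows that the terms containing $a$ cancel in \eqref{eq:first}. Hence $|\partial_\theta E|_{\theta=0}|\le\int|\Ric_{u'}|\,d\,u'\,dv_{g'}$. By \eqref{eq:init} this is at most $C\|\Ric_{u'}\|_\infty\|\nabla d\|_{L^2}$. We may thus take $e(\ell)=E(g',u')-C\|\Ric_{u'}\|_\infty^2$.
\end{proof}

\subsection{Cheeger deformations}
For $g\in\cC$ and $s>-1/\sup V$, put $\gamma=\sqrt{1+s}$ and $N=\sqrt{1+sV}$, and define
\[
g^s=\gamma^2\big(g-sN^{-2}\,\xi^\flat\otimes\xi^\flat\big).
\]
We pull this metric back by an equivariant diffeomorphism, depending smoothly on $s$, which equals $r\mapsto r/\gamma$ near infinity and is the identity for $s=0$. Then $g^s\in\cC$.

Take a $G$-orthonormal frame with $e_1$ parallel to $\xi$, and let $B_{ab}$ be the components of $\nabla G$ in it. Then
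\begin{equation}\label{eq:B}
|\nabla V|^2=V^2|B_{11}|^2,\qquad 2|\nabla\xi|^2=V\big(|B_{11}|^2+|B_{12}|^2\big).
\end{equation}

\begin{lemma}\label{lem:cheeger}
We have $\ell(g^s)=\gamma\ell(g)$ and
\[
E(g^s,u_{g^s})=\gamma\Big[E(g,u_g)-\int_M\Gamma_s\,u_g\,dv_g\Big],
\]
where $\Gamma_s=\frac14(1-N^{-4})|B_{11}|^2+\frac12(1-N^{-2})|B_{12}|^2$. If $s>0$, then $\Gamma_s\ge s|\nabla\xi|^2/(2N^2)$.
\end{lemma}

\begin{proof}
The deformation preserves the conformal structure of $\Sigma$ and replaces $\rho$ by $\gamma^2\rho/N$. So $\varrho_{g^s}=\gamma\varrho_g$ and $u_{g^s}=u_gN/\gamma$. This proves the first claim. Integrating by parts,
\[
E(g,u)=\lim_{L\to\infty}\Big[\int_{r=L}\big((\operatorname{div}h-d\Tr h)(\partial_r)-2\partial_ru\big)-\int_{r\le L}R_u\,u\,dv\Big].
\]
Apart from the homothety, $G^{-1}$ is replaced by $G^{-1}+s\,\xi\otimes\xi$. This lowers $\frac14|\nabla G|^2$ by $\Gamma_s$. By \eqref{eq:Ru}, the density $R_u\,u\,dv$ becomes $\gamma(R_u+\Gamma_s)u\,dv$.

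In the boundary term, the fiber direction contributes $-\partial_rV$. To first order at infinity, the horizontal part of $h$ is unchanged, $V-1$ becomes $(V-1)/\gamma^2$, and $u$ increases by $s(V-1)/(2\gamma^2)$. The last two changes cancel. The dilation then multiplies the flux by $\gamma$. The bound on $\Gamma_s$ follows from \eqref{eq:B}.
\end{proof}

\begin{corollary}\label{cor:apriori}
Let $g$ be admissible with $V\le V_0$ and $|\ell(g)|+\max_{j,k}\ell_j/\ell_k\le D$. Then
\[
\Lambda(g)\le q(\sqrt{u_g})+\int_M|\nabla\xi|^2u_g\,dv\le C(D,V_0,m(g)).
\]
\end{corollary}

\begin{proof}
Choose $\gamma\ge2$ with $|\gamma\ell(g)|=2D$. Then $\gamma\ell(g)$ lies in a compact set depending only on $D$, and $\Gamma_s\ge c(V_0)|\nabla\xi|^2$. Proposition \ref{prop:wall} for $g^s$, Lemma \ref{lem:cheeger} and \eqref{eq:El} give
\[
m(g)-q(\sqrt{u_g})-\int\Gamma_su_g\,dv\ge e(\gamma\ell(g))/\gamma\ge-C .\qedhere
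\]
\end{proof}

\subsection{The perturbations}
\begin{proposition}\label{prop:family}
For small $s\ne0$, the metric $g_s=(N/\gamma)\,g_*^s$ is admissible, and
\[
g_s-g_*=O(|s|r^{-1}),\qquad\ell(g_s)=\gamma\ell_*,\qquad\lambda_{\ALF}(g_s)>0 .
\]
It is balanced if $g_*$ is.
\end{proposition}

\begin{proof}
The factor $N/\gamma$ tends to $1$ at infinity, so it does not change the rod lengths. Only the scalar curvature and $\lambda_{\ALF}$ need to be computed.

Let $\bar g=\gamma^{-2}g_*^s$ and $P=\log N$, and let $\Delta$ be the Laplacian of $g_*$. On invariant functions, $\Delta_{\bar g}=\Delta-\nabla P\cdot\nabla$. Formula \eqref{eq:Ru} with $u=N$ gives $R_{\bar g}=\Gamma_s+2\Delta P-|\nabla P|^2$. Using $\Delta V=2|\nabla\xi|^2$ and \eqref{eq:B}, we find
\[
R_{\bar g}-6N^{-1/2}\Delta_{\bar g}N^{1/2}=\Gamma_s-\Delta P+\tfrac12|\nabla P|^2=\frac{3s^2|\nabla V|^2}{8N^4}.
\]
Hence $R_{g_s}=3s^2|\nabla V|^2/(8\gamma N^5)$, which is nonnegative and $O(s^2r^{-4})$. By \eqref{eq:init},
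\[
\Lambda(g_s)=\int R_{g_s}+O(s^4)=\tfrac38s^2\int|\nabla V|^2+O(s^3).
\]

Let $\Phi=\int\Delta V$ be the flux of $V$. As in Lemma \ref{lem:cheeger}, $m(g_*^s)=\gamma(m_*+s\Phi/\gamma^2)$. The conformal factor subtracts $3s\Phi/(2\gamma)$, so $m(g_s)=\gamma m_*-s\Phi/(2\gamma)$. By \eqref{eq:first}, the function $E(g_s,1)=m(g_s)+O(s^2)$ is stationary at $s=0$. This forces $m_*=\Phi$. Therefore
\[
\lambda_{\ALF}(g_s)=\frac{s^2}{8}\Big(3\int|\nabla V|^2-\Phi\Big)+O(s^3).
\]

The bracket is positive by the argument of \cite{Ozu26}, which we recall. Let $\psi$ be the twist potential, $d\psi=\iota_\xi{*}d\xi^\flat$, normalized to vanish at infinity. Then $V\Delta V=|\nabla V|^2+|\nabla\psi|^2$, so $\Phi=\int\Delta(V^2/2)=\int(2|\nabla V|^2+|\nabla\psi|^2)$. The functions $\chi_\pm=V\pm\psi$ tend to $1$. Their Laplacians are positive multiples of the squared norms of the two halves of $d\xi^\flat$. Neither half vanishes identically, since $g_*$ is not half-flat. Thus $\chi_\pm<1$, and the bracket equals
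\[
\int\langle\nabla\chi_+,\nabla\chi_-\rangle=\int(1-\chi_-)\,\Delta\chi_+>0 .\qedhere
\]
\end{proof}

\section{Noncollapsing uniformly in time}

From now on $(g(t))_{t\in[0,\infty)}$ is a Ricci flow of admissible metrics, with bounded curvature on compact time intervals. Constants may depend on $g(0)$ but not on $t$.

Write $K=K(x,t;\cdot,t-\tau)$ for the conjugate heat kernel and $d\nu=K\,dv$. For a probability density $U$, set
\[
S(U)=-\int U\log U,\qquad F(U)=q(\sqrt U),\qquad\cW=\tau F+S-2\log(4\pi\tau)-4 .
\]
Along the conjugate heat flow, $dS/d\tau=F$ and $F$ is nonincreasing in $\tau$. The pointed Nash entropy is $\cN_{x,t}(\tau)=S(K)-2\log(4\pi\tau)-2$. We use the following facts, stated for dimension four and $R\ge0$.
\begin{enumerate}
\item[(H1)] $\cN_{x,t}$ is nonincreasing in $\tau$ and $\sqrt{2/\tau}$-Lipschitz in $x$. Also $F(K)\le2/\tau$ and $K\le C\tau^{-2}e^{-\cN_{x,t}(\tau)}$ \cite{Bam20a}.
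\item[(H2)] The variance of a function $\psi$ with respect to $\nu$ is at most $2\tau\int|\nabla\psi|^2d\nu$ \cite{HN14}.
\item[(H3)] The kernels based at $(x,t)$ and $(x',t)$ satisfy $\int K\log(K/K')\le d_t(x,x')^2/(4\tau)$. This is the logarithmic Harnack inequality \cite{KS21}.
\end{enumerate}
The results of \cite{Bam20a,Bam20b} apply to complete flows with bounded curvature on compact time intervals; see the appendix of \cite{Bam21}.

Let $H\subset T^2$ be the closure of the flow of $\xi$, and let $\bar K$ be the average of $K$ over $H$.

\begin{lemma}\label{lem:entropy}
If $t\ge1$ and $V(x,t)\ge\frac18$, then $S(\bar K)\ge\frac32\log\tau-C$ for $0<\tau\le t$.
\end{lemma}

\begin{proof}
Put $\bar V=\int V\,d\nu$ and $J=\int|\nabla\xi|^2d\nu$. These are also the averages with respect to $\bar K$. By \eqref{eq:V}, $d\bar V/d\tau=2J$. Hence $\bar V\ge\frac18$ and $\int_0^tJ\,d\tau\le V_0/2$.

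Since $\bar K$ is invariant under $\xi$, we have $\nabla^2\log\bar K(\xi,\xi)=\frac12\langle\nabla V,\nabla\log\bar K\rangle$. With \eqref{eq:V}, this gives $\int\Ric_{\bar K}(\xi,\xi)\bar K=J$. Let $A=\Ric_{\bar K}-g/(2\tau)$ and $a=1/(2\tau\bar V)$. The inequality $|A|^2\ge-2aA(\xi,\xi)-a^2V^2$ and Perelman's formula give
\[
-\frac{d\cW}{d\tau}=2\tau\int|A|^2\bar K\ge\frac1{2\tau}-\frac{2J}{\bar V}-\frac{\mathrm{Var}_\nu(V)}{2\tau\bar V^2}\ge\frac1{2\tau}-CJ ,
\]
where the last step uses (H2). Integrating from $\tau$ to $t$ and using \eqref{eq:init},
\[
\cW(\tau)\ge\mu(g(0),t)+\tfrac12\log(t/\tau)-C\ge-\tfrac12\log\tau-C .
\]
Finally $\tau F(\bar K)\le2$, by (H1) and the convexity of $F$.
\end{proof}

\begin{proposition}\label{prop:sob}
Let $t\ge1$. Every $T^2$-invariant Lipschitz function $\varphi$ with compact support in $\{V(\cdot,t)\ge\frac18\}$ satisfies $\|\varphi\|_{L^6}^2\le C\,q(\varphi)$ with respect to $g(t)$.
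\end{proposition}

\begin{proof}
Normalize $\int\varphi^2=1$ and write $q=q(\varphi)$. The conjugate heat flow $U(\tau)$ of $\varphi^2$ is a mixture of the kernels $\bar K$ of Lemma \ref{lem:entropy}. Since $S$ is concave and $dS/d\tau=F\le q$,
\[
S(\varphi^2)\ge S(U(\tau))-\tau q\ge\tfrac32\log\tau-\tau q-C\qquad(\tau\le t).
\]
If $q\ge1/t$, take $\tau=1/q$. If $q<1/t$, use the first inequality with $\tau=t$, and apply \eqref{eq:init} with parameter $1/q$ to $U(t)$. In both cases $S(\varphi^2)\ge-\frac32\log q-C$.

By Jensen's inequality, $S(\varphi^2)\le\log\Vol(\operatorname{supp}\varphi)$. We obtain the Faber-Krahn inequality $q\ge c\,\Vol(\operatorname{supp}\varphi)^{-2/3}$. Applying it to the dyadic truncations of $|\varphi|$ gives the Sobolev inequality \cite{BCLS95}. The truncations remain invariant, and their energies add up to at most $q(\varphi)$ because $R\ge0$.
\end{proof}

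\begin{definition}
A point $(x,t)$ is \emph{$Y$-noncollapsed} if $\cN_{x,t}(\tau)\ge-\frac12\log(1+\tau)-Y$ for $0<\tau\le t$.
\end{definition}

\begin{proposition}\label{prop:nc}
If $t\ge1$, $V(x,t)\ge\frac18$ and $\operatorname{diam}_t(Hx)\le D$, then $(x,t)$ is $Y(D)$-noncollapsed. Points within distance $L$ of a $Y$-noncollapsed point, at the same time $t\ge1$, are $Y'(Y,L)$-noncollapsed.
\end{proposition}

\begin{proof}
By invariance of $\bar K$, convexity and (H3),
\[
S(\bar K)-S(K)=\int K\log(K/\bar K)\le D^2/(4\tau).
\]
For $\tau\ge1$, the two claims now follow from Lemma \ref{lem:entropy} and from the Lipschitz bound in (H1). For $\tau\le1$, use the monotonicity of $\cN$.
\end{proof}

\section{Curvature bounds at late times}

In this section we assume in addition that $\Lambda(g(t))$ is bounded. Being monotone, it then converges. At a $Y$-noncollapsed point, (H1) gives
\begin{equation}\label{eq:K}
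K\le C(Y)\big(\tau^{-2}+\tau^{-3/2}\big).
\end{equation}

\begin{lemma}\label{lem:R}
If $(x_i,t_i)$ are $Y$-noncollapsed and $t_i\to\infty$, then $\int_0^1\!\int_M\min(R,1)\,d\nu_i\,d\tau\to0$.
\end{lemma}

\begin{proof}
Let $u_i=\varphi_i^2$ be a conjugate heat solution as in \eqref{eq:mono}, with $q(\varphi_i)\le\Lambda+1/i$ at time $t_i$. Then $q(\varphi_i)\le C$ on $[0,t_i]$. We drop the index $i$. Fix $0<a<1<b$. Since $\Lambda$ converges, \eqref{eq:mono} gives
\begin{equation}\label{eq:small}
\sup_{\tau\le b}\big(q(\varphi)-\Lambda\big)\to0,\qquad\int_0^b\!\!\int_M|\Ric_u|^2u\,dv\,d\tau\to0 .
\end{equation}

Let $I(\tau)=\int(4|\nabla\varphi|^2+R\varphi^2)\,d\nu$. We multiply the identity
\[
2u\Tr\Ric_u=4|\nabla\varphi|^2+R\varphi^2+\varphi(R\varphi-4\Delta\varphi)
\]
by $K$ and integrate. This gives $I=2\int u\Tr\Ric_u\,d\nu-q(\varphi,\varphi K)$, where $q(\cdot,\cdot)$ is the bilinear form of $q$. The inequality $q(\varphi+\epsilon\varphi K)\ge\Lambda$ holds for all real $\epsilon$, so
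\[
q(\varphi,\varphi K)^2\le(q(\varphi)-\Lambda)\,q(\varphi K).
\]
For $\tau\ge a$, both $\|K\|_{L^2}$ and $q(\varphi K)$ are bounded, by \eqref{eq:K} and $F(K)\le2/\tau$. Hence \eqref{eq:small} yields
\begin{equation}\label{eq:I}
\int_a^bI\,d\tau\to0 .
\end{equation}

It remains to show that $u$ is not small where $\nu$ lives. Put $\Theta(\tau)=\int u\,d\nu$. Then
\[
|\Theta'|=\Big|\int\big(RuK+2\langle\nabla u,\nabla K\rangle\big)\,dv\Big|\le I+C(I/\tau)^{1/2}.
\]
By \eqref{eq:I}, the variation of $\Theta$ on $[a,b]$ tends to zero. For $\tau\ge1$, \eqref{eq:K} gives $I\le C\tau^{-3/2}$. So the variation of $\Theta$ on $[b,t_i]$ is at most $Cb^{-1/4}$.

At time $0$, the function $1-\varphi$ takes values in $[0,1]$ and is bounded in $L^6$ by \eqref{eq:init}. There $K\le Ct_i^{-3/2}$, so $\Theta(t_i)\to1$. Letting $i\to\infty$ and then $b\to\infty$, we see that $\Theta\to1$ uniformly on $[a,1]$. Since $\min(R,1)\le Ru+(1-u)$, the lemma follows from \eqref{eq:I} on letting $a\to0$.
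\end{proof}

We need two further results of Bamler.
\begin{enumerate}
\item[(H4)] There is $\epsilon_0>0$ such that $\cN_{x,t}(L^2)\ge-\epsilon_0$ implies $|\Rm|\le(\epsilon_0L)^{-2}$ on the backward parabolic ball of radius $\epsilon_0L$ at $(x,t)$. This ball is noncollapsed \cite{Bam20a}.
\item[(H5)] Consider pointed four-dimensional flows, defined on intervals exhausting $(-\infty,0]$, whose Nash entropies converge to the same constant $W$ for every $\tau>0$. A subsequence converges to a shrinking soliton orbifold with isolated singularities. On the regular part, the metrics and conjugate heat kernels converge smoothly. If the limit has $R=0$, it is a flat cone $\RR^4/\Gamma$ with $|\Gamma|=e^{-W}$ \cite[Section 2, in particular Theorem 2.46]{Bam20b}.
\end{enumerate}

\begin{proposition}\label{prop:reg}
For each $Y$ there are $t_0$ and $\tau_0>0$ such that $\cN_{x,t}(\tau_0)\ge-\epsilon_0$ at every $Y$-noncollapsed point with $t\ge t_0$. If $(x_i,t_i)$ are $Y$-noncollapsed and $t_i\to\infty$, then a subsequence of $(M,g(t_i),x_i)$ converges smoothly to a complete Ricci-flat manifold.
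\end{proposition}

\begin{proof}
Suppose that the first claim fails along a sequence $(x_i,t_i)$. The monotone functions $\cN_{x_i,t_i}$ subconverge pointwise on $(0,1]$, and the limit tends to some $W\in[-Y,-\epsilon_0]$ as $\tau\to0$. Choose $r_i\to0$ slowly enough that $\cN_{x_i,t_i}(r_i^2\tau)\to W$ for every $\tau$, and that the integral in Lemma \ref{lem:R} is $o(r_i^2)$. By (H5), the rescaled flows subconverge to $\RR^4/\Gamma$ with $\Gamma$ nontrivial. Thus $M$ carries $T^2$-invariant metrics with regions converging smoothly to $(\RR^4\setminus\{0\})/\Gamma$.

If $L$ is large, no element of $T^2$ can move a point of radius $1$ to radius $L$ for infinitely many $i$. Otherwise, in the limit, a neighborhood of the unit sphere $S^3/\Gamma$ would embed isometrically in a Euclidean ball, although it has nontrivial holonomy. The same holds at every scale and for inverse elements. As $T^2$ is connected, its orbits stay in compact annuli.

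Consequently any sequence of elements of $T^2$ subconverges to an isometry of the punctured cone, and such an isometry preserves the radius. The $T^2$-average of the radius is therefore $C^1$-close to the radius on a fixed annulus. One of its level sets is an invariant hypersurface diffeomorphic to $S^3/\Gamma$.

A closed connected invariant hypersurface of $M$ lies over a closed curve in $\Sigma$ or over an arc joining two rods. Its fundamental group is $\mathbb Z^3$ or $\mathbb Z^2/\langle v_j,v_k\rangle$. By \eqref{eq:table}, $\det(v_j,v_k)\in\{0,\pm1\}$, so this group is never finite and nontrivial. This contradiction proves the first claim.

By Proposition \ref{prop:nc} and (H4), the geometry is then uniformly bounded in a backward parabolic neighborhood of each point at bounded distance from $x_i$. Shi's estimates give a smooth complete limit. On a smaller neighborhood, the heat kernel based at such a point has a positive lower bound for $\tau$ in compact subsets of a small interval $(0,\tau_1]$. Lemma \ref{lem:R} shows that the local limit flow has $R=0$. Then $\partial_tR=\Delta R+2|\Ric|^2$ gives $\Ric=0$.
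\end{proof}

\section{Convergence to the instanton and proof of the theorems}

\begin{proposition}\label{prop:conv}
Let $(g(t))_{t\ge0}$ be as in Section 3, and suppose that $|\ell|+\max_{j,k}\ell_j/\ell_k$ is bounded along a sequence $t_i\to\infty$. Then a subsequence of $(M,g(t_i))$, based at the first fixed point, converges smoothly to $(M,g_*)$, and $\ell(g(t_i))\to\ell_*$ along it.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:apriori} and monotonicity, $\Lambda$ is bounded, so Section 4 applies. We work at time $t_i$ and write $u_i=u_{g(t_i)}$.

\emph{Step 1: a volume bound.} Let $w_i$ minimize $q(w)+\int|\nabla\xi|^2w^2$ among functions tending to $1$ at infinity. It is invariant, $0<w_i\le1$, and
\[
4\Delta w_i=(R+|\nabla\xi|^2)w_i .
\]
By Corollary \ref{cor:apriori}, $q(w_i)+\int|\nabla\xi|^2w_i^2$ and $q(\sqrt{u_i})$ are bounded. Put
\[
P_i=\min(V,w_i),\qquad Q_i=|V-1|+|w_i-1|+|\sqrt{u_i}-1| .
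\]
Apply Proposition \ref{prop:sob} to $\chi_1(P_i)\chi_2(Q_i)$, where $\chi_1$ rises from $0$ to $1$ on $[\frac18,\frac14]$ and $\chi_2$ does so on $[\frac\delta2,\delta]$. This function has compact support. Its energy is bounded, because $w_i\ge\frac18$ on its support and $|\nabla V|^2\le4V_0|\nabla\xi|^2$. Hence
\begin{equation}\label{eq:vol}
\Vol\{P_i\ge\tfrac14,\ Q_i\ge\delta\}\le C(\delta).
\end{equation}

\emph{Step 2: a nonflat limit.} At the first fixed point $p$ we have $P_i=0$, while $P_i\to1$ at infinity. Starting from $p$, follow the rod of $v_0$ to the first point $x_i$ where $P_i=\frac12$. The orbit of $x_i$ is a circle which $\xi$ traverses in a fixed time, so its length is bounded. By Propositions \ref{prop:nc} and \ref{prop:reg}, $(M,g(t_i),x_i)$ subconverges to a complete Ricci-flat manifold $(X,h,x_\infty)$.

The Killing field $\xi$ is bounded, and $v_0$ vanishes at $x_i$ with derivative of fixed norm. So both converge, and we may take the convergence to be $T^2$-equivariant. The functions $w_i$ subconverge to $w$. On $X$ we put $P=\min(V,w)$, and we have
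\[
\Delta V=2|\nabla\xi|^2,\qquad4\Delta w=|\nabla\xi|^2w,\qquad\int_X|\nabla\xi|^2w^2<\infty .
\]
By \eqref{eq:vol}, the set $\{\frac14<P<\frac34\}\subset X$ has finite volume.

If $\xi$ were parallel, then $V$ would be constant, and so would $w$ by Yau's Liouville theorem. Then $P\equiv\frac12$ on a manifold of infinite volume, which is impossible. A bounded Killing field on a complete flat manifold is parallel, so $X$ is not flat. By the splitting theorem, $X$ has one end.

\emph{Step 3: the set $Z=\{P=\frac12\}$ is compact.} We first show that the $H$-orbits in $Z$ have bounded diameter. This is clear if $H$ is a circle. Suppose that $H=T^2$. Then $\xi$ is not a multiple of a rod vector, so the orbits over the rods have bounded length. It is therefore enough to bound the distance $d(y)$ from $y\in Z$ to the rods.

Away from the rods, $\Ric=0$ says that $G$ is a harmonic map from $X$ to the positive matrices. In the orbit directions its Hessian is $\frac12dG(\nabla G_{ab})$, which has squared norm at least $\frac18|\nabla G|^4$. Bochner's formula gives $\Delta|\nabla G|^2\ge\frac14|\nabla G|^4$. The Cheng-Yau cutoff argument and \eqref{eq:B} then give
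\begin{equation}\label{eq:KO}
|\nabla G|\le C/d,\qquad|\nabla\xi|+|\nabla V|\le C/d .
\end{equation}
In particular $|\Delta w|\le C/d^2$. By the scale-invariant H\"older estimate on manifolds with $\Ric\ge0$, there is a uniform $\epsilon>0$ such that $\frac14<P<\frac34$ on the tube $U$ of radius $\epsilon d(y)$ about the orbit of $y$. So $\Vol(U)\le C$.

By Bishop-Gromov, the tube of half the radius has volume at least $c\Vol(U)$. Proposition \ref{prop:sob} passes to the limit, and for a cutoff of the distance to the orbit it gives $\Vol(U)^{1/3}\le C\,d(y)^{-2}\Vol(U)$. Thus $d(y)\le C$.

Propositions \ref{prop:nc} and \ref{prop:reg} now give uniformly bounded geometry near all points of $Z$. Each of them is the center of a ball of definite radius and volume on which $\frac14<P<\frac34$. That set has finite volume, so $Z$ is bounded.

\emph{Step 4: identification of the limit.} The functions $V$ and $w$ are bounded, subharmonic and nonconstant, so their suprema exceed $\frac12$. By \cite{Li86}, their averages over large balls tend to these suprema. Since $X$ has one end and $Z$ is compact, $P>\frac12$ outside a compact set. The segment of the rod from $x_i$ to $p$ lies in $\{P_i\le\frac12\}$. Hence $p$ stays at bounded distance from $x_i$ and converges to a fixed point in $X$.

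It also follows that $\int_X|\nabla\xi|^2<\infty$. Moreover $|\nabla\xi|$ is bounded. Indeed, Propositions \ref{prop:nc} and \ref{prop:reg} bound it on the part of the end where the $H$-orbits have bounded diameter, and \eqref{eq:KO} bounds it on the rest. On a Ricci-flat $4$-manifold, a Killing field satisfies $|\nabla^2\xi|^2=\frac14V|\Rm|^2$. So on the end
\[
\Delta|\nabla\xi|^2\ge2|\nabla^2\xi|^2-C|\Rm||\nabla\xi|^2\ge|\nabla^2\xi|^2-C|\nabla\xi|^2 .
\]
Integrating against the square of a cutoff gives $\int_X|\nabla^2\xi|^2<\infty$, and hence $\int_X|\Rm|^2<\infty$.

Exhaust $X$ by compact connected invariant domains with connected complements. They embed equivariantly in $M$, together with any compact part of their complements. Every boundary curve separates the half-plane $\Sigma$, so each domain is bounded by a single curve. For a large domain, this is an arc from the rod of $v_0$ to the rod of some $v_k$ with $k\ge1$. Therefore $X$ is simply connected and has rod vectors $v_0,\dots,v_k$. By Lemma \ref{lem:class}, it is homothetic to $(M,g_*)$. By \eqref{eq:vol}, the limit of $V$ at infinity in $X$ is $1$, so the homothety is an isometry.

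\emph{Step 5: the rod lengths.} The functions $\varrho_{g(t_i)}$ are positive and harmonic, and vanish on the rods. By reflection and Harnack's inequality, suitable multiples of them subconverge smoothly to a positive harmonic function on the orbit space of $g_*$ that vanishes on the boundary. This space is conformally a half-plane, so the limit is a multiple of $\varrho_{g_*}$. Hence $u_i$ subconverges locally uniformly to a constant $c\in[0,\infty]$. By \eqref{eq:vol}, $c=1$. The rod lengths are the integrals of $|\nabla\varrho|$ along the finite rods, so they converge to $\ell_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \eqref{eq:El}, Proposition \ref{prop:wall} and monotonicity,
\begin{equation}\label{eq:final}
e(\ell(g(t)))\le m_*-\lambda_{\ALF}(g(t))\le m_*-\lambda_{\ALF}(g)<m_*
\end{equation}
for as long as the flow exists. If both alternatives in (1) fail, Proposition \ref{prop:conv} gives times $t_i$ with $\ell(g(t_i))\to\ell_*$. Then $e(\ell(g(t_i)))\to m_*$, which contradicts \eqref{eq:final}.

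Under the hypotheses of (2), $\ell(g(t))$ is a multiple of $\ell_*$ for all $t$, since the flow preserves isometries. By \eqref{eq:final} it never equals $\ell_*$, and by continuity it stays on one side of $\ell_*$. The ratios $\ell_j/\ell_k$ equal $1$, so (2) follows from (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For small $s<0$, the metric $g_s$ of Proposition \ref{prop:family} has $\lambda_{\ALF}(g_s)>0$ and $\ell(g_s)=\sqrt{1+s}\,\ell_*$. Its Ricci flow is singular by Theorem \ref{thm:B}(2).
\end{proof}

\end{document}
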